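\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newtheorem*{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{Rem}{Remark}
\def\real{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esssup}{ess\,sup}
\begin{document}
\title[Reversed Multilinear Hardy-Littlewood-Sobolev Inequality]
{The Reversed Multilinear Hardy-Littlewood-Sobolev Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The sharp reversed multilinear Hardy-Littlewood-Sobolev inequality is proved, with all
extremals, in every dimension $n\ge2$, for any number of functions and all positive
exponents. In particular the round metric minimizes the partition function of the log gas
among conformal metrics of given volume, at every temperature. The proof uses a new
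symmetrization adapted to repulsive interactions. Sharp inequalities are also obtained on
the circle and on complex projective space.
\end{abstract}
\maketitle

The multilinear Hardy-Littlewood-Sobolev inequality
\begin{gather*}
\int_{(S^n)^m}\prod_k F(\xi_k)\prod_{i<j}|\xi_i-\xi_j|^{-\gamma}\,d\xi
\le \|F\|_{L^p(S^n)}^m\int_{(S^n)^m}\prod_{i<j}|\xi_i-\xi_j|^{-\gamma}\,d\xi\ ,\\
0<\gamma<2n/m\ ,\qquad 1/p=1-(m-1)\gamma/2n
\end{gather*}
is Beckner's extension (\cite{B95}, \cite[Theorem 15]{B13}) of Lieb's theorem \cite{Lieb}
to $m$ attracting particles. Here $d\xi$ is normalized surface measure. When the sign of
the exponent is changed the particles repel, and the integral becomes the partition function
of a log gas in an external field. The Coulomb gas on $S^2$ and the circular ensembles of
random matrix theory are of this kind \cite{For}. Conformal invariance persists, now with
$p<1$, and the natural question is whether the inequality reverses with the same extremals.

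For $m=2$ it does, by the theorem of Dou and Zhu \cite{DZ} (see also \cite{B15}, \cite{NN},
and \cite{GPX} for recent bilinear variants). For $m\ge3$ the Brascamp-Lieb-Luttinger
rearrangement inequality \cite{BLL}, on which the attractive case depends, is unavailable
because the kernels increase. I know of no earlier sharp result of this type for three or
more repelling particles. The purpose of this paper is to prove that
\begin{equation}\label{main}
\int_{(S^n)^m}\prod_i F_i(\xi_i)\prod_{i<j}|\xi_i-\xi_j|^{\beta_{ij}}\,d\xi
\ \ge\ \prod_i\|F_i\|_{L^{p_i}(S^n)}\int_{(S^n)^m}\prod_{i<j}|\xi_i-\xi_j|^{\beta_{ij}}\,d\xi
\end{equation}
for all $n\ge2$, $m\ge2$, $F_i\ge0$ and $\beta_{ij}=\beta_{ji}\ge0$, where
\begin{equation}\label{exponents}
\frac1{p_i}=1+a_i\ ,\qquad a_i=\frac1{2n}\sum_{j\ne i}\beta_{ij}\ ,
\end{equation}
and to find all cases of equality (Theorem~\ref{thm:HLS}). The inequality follows from a
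stronger comparison of energy distributions (Theorem~\ref{thm:major}). On the circle
\eqref{main} holds when the functions $F_i^{p_i}$ coincide, and it can fail otherwise.

\section{Layers and lemniscates in the plane}

The symmetrization will act on one complex variable at a time. A planar density is cut into
thin layers, and each layer is replaced by a circle whose radius plays the part of its
logarithmic capacity. This does not lower the entropy, and the replacement can be undone by
a holomorphic motion of the points. The layers are a discrete form of the decomposition into
equilibrium measures of Buyarov and Rakhmanov \cite{BR}, that is, of Hele-Shaw flow. The link
between that flow and holomorphic discs is due to Ross and Witt Nystr\"om \cite{RWN}, and the
behavior of the entropy was suggested by the convexity theorem of Berman and Berndtsson
\cite{BB}. None of these results is needed in the proofs.

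For a probability density $\lambda$ on a Euclidean space write
$h(\lambda)=-\int\lambda\log\lambda$. If $\lambda$ is a bounded, compactly supported
probability density on $\CC$, put
$$U^\lambda(z)=\int\log|z-\zeta|\,\lambda(\zeta)\,d\zeta\ ,\qquad
r(\lambda)=\exp\big(\min_{\CC}U^\lambda\big)\ .$$
The potential $U^\lambda$ is $C^1$ and tends to $+\infty$ at infinity. Take points
$\zeta_1,\dots,\zeta_N\in\supp\lambda$, depending on $N$, whose empirical measures converge
weakly to $\lambda$. Since translation is continuous in $L^1_{\rm loc}$,
\begin{equation}\label{approx}
\frac1N\sum_k\log|z-\zeta_k|\to U^\lambda(z)\ ,\qquad
\frac1N\sum_k\frac1{z-\zeta_k}\to\int\frac{\lambda(\zeta)\,d\zeta}{z-\zeta}
\qquad\text{in }L^1_{\rm loc}\ .
\end{equation}
Layers are produced by a constrained energy problem of the type introduced in \cite{Rak}.

\begin{Lem}[Outer layer]
Let $\rho\ge0$ be bounded with compact support in $\CC$, and let $0<\alpha<\int\rho$. There is
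a probability density $\lambda$ with $\alpha\lambda\le\rho$ such that
$U^\lambda=\log r(\lambda)$ on $\supp(\rho-\alpha\lambda)$.
\end{Lem}

\begin{proof}
The probability densities $\lambda\le\rho/\alpha$ form a weakly compact subset of $L^2$. The
energy $\int U^\lambda\lambda$ is weakly continuous there, because the logarithmic kernel is
square integrable on bounded sets. Let $\lambda$ maximize it, and let $c=U^\lambda(z_0)$ be the
minimum of $U^\lambda$ on $\supp\lambda$. By the minimum principle $U^\lambda\ge c$ everywhere.
Suppose $U^\lambda(z_1)>c$ at a point $z_1$ of $\supp(\rho-\alpha\lambda)$. Remove a small
multiple of $\lambda$ from a small disc about $z_0$, and add the same mass as a multiple of
$\rho-\alpha\lambda$ in a small disc about $z_1$. This respects the constraints and increases
the energy to first order, a contradiction.
\end{proof}

By a \emph{model} we mean radii $0<R_0<\dots<R_B$ together with monic polynomials
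$Q_1,\dots,Q_B$ of a common degree $N$. Choose $b\in\{1,\dots,B\}$ uniformly, then $w$
uniformly in the annulus $\Omega_b=\{R_{b-1}<|w|<R_b\}$, and then $z$ uniformly among the $N$
roots of
$$Q_b(z)=w^N\ .$$
The radial density $\rho^\#$ of $w$ is the \emph{center} of the model, and the law
$\tilde\rho$ of $z$ is its \emph{boundary law}.

\begin{thm}\label{thm:plane}
Let $\rho$ be a bounded, compactly supported probability density on $\CC$. There is a sequence
of models whose boundary laws are supported in a fixed disc and converge weakly to $\rho$, and
whose centers satisfy $\liminf h(\rho^\#)\ge h(\rho)$.
\end{thm}

\begin{proof}
\emph{Layers.} Fix $B\ge2$ and put $\eta=B^{-2}$, $\alpha=(B+1)^{-1}-\eta$. Apply the lemma
repeatedly, each time to what remains of $\rho$, removing the masses
$\alpha,\eta,\alpha,\eta,\dots$ in turn. This gives
$$\rho=\sum_{b=0}^B(\eta\nu_b+\alpha\lambda_b)\ ,$$
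where the probability densities $\nu_0,\lambda_0,\nu_1,\lambda_1,\dots,\nu_B,\lambda_B$ are
listed from the inside out, and $\nu_0$ is the normalized final remainder. The potential of
each layer takes its minimum value on the supports of all layers that precede it. So if
$\kappa$ precedes $\kappa'$,
\begin{equation}\label{mutual}
\log r(\kappa)\le\int U^\kappa\kappa'=\int U^{\kappa'}\kappa=\log r(\kappa')\ .
\end{equation}
Set $R_b=r(\nu_b)$, so that $R_b\le r(\lambda_b)\le R_{b+1}$ for $b<B$, and
$R_B\le r(\lambda_B)$. Clearly $R_B\le\operatorname{diam}\supp\rho$. Since
$\nu_0\le B^2\|\rho\|_\infty$, comparison with the potential at the center of a uniform disc
gives $R_0\ge c/B$, where $c>0$ depends only on $\rho$. Hence $\log(R_B/R_0)=O(\log B)$.

\emph{Entropy.} Fix $0\le b<B$ and let $f(z)=\int(z-\zeta)^{-1}\nu_b(\zeta)\,d\zeta$, so that
$|f|=|\nabla U^{\nu_b}|$. The gradient of $U^{\nu_{b+1}}$ vanishes on $\supp\lambda_b$, where
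this potential is minimal. The function $\varphi=\nu_b-\nu_{b+1}$ has mean zero. Use Green's
formula, \eqref{mutual} and the bound $\int U^\kappa\kappa\ge\log r(\kappa)$ to get
\begin{equation}\label{dirichlet}
\int_{\supp\lambda_b}|f|^2\le\int_\CC|\nabla U^\varphi|^2=-2\pi\int U^\varphi\varphi
\le2\pi\log\frac{R_{b+1}}{R_b}\ .
\end{equation}
Next approximate $f$ as in \eqref{approx} by $f_N=Q'/(NQ)$, where $Q=\prod(z-\zeta_k)$ and
$\zeta_k\in\supp\nu_b$. We have $U^{\lambda_b}=\log r(\lambda_b)$ at the $N$ zeros of $Q$, and
$U^{\lambda_b}\ge\log r(\lambda_b)$ at the $N-1$ zeros of the monic polynomial $Q'/N$.
Therefore
$$\int\lambda_b\log|f_N|\ge-\log r(\lambda_b)\ge-\log R_{b+1}\ .$$
Replace $|f_N|$ by $\varepsilon+|f_N|$, let $N\to\infty$, and then let $\varepsilon\to0$. This
shows that $\int\lambda_b\log|f|\ge-\log R_{b+1}$. By Jensen's inequality
$$h(\lambda_b)+\int\lambda_b\log|f|^2\le\log\int_{\supp\lambda_b}|f|^2\ .$$
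Together with \eqref{dirichlet} this gives $R_b<R_{b+1}$ and
$$h(\lambda_b)\le\log\Big(2\pi R_{b+1}^2\log\frac{R_{b+1}}{R_b}\Big)
\le\log|\Omega_{b+1}|+2\log\frac{R_{b+1}}{R_b}\ ,$$
because $|\Omega_{b+1}|=\pi(R_{b+1}^2-R_b^2)\ge2\pi R_b^2\log(R_{b+1}/R_b)$. The entropy of an
average of $B$ densities is at most their average entropy plus $\log B$. So the center built
from these radii satisfies
$$h(\rho^\#)=\log B+\frac1B\sum_{b=1}^B\log|\Omega_b|
\ge h\Big(\frac1B\sum_{b=0}^{B-1}\lambda_b\Big)-\frac2B\log\frac{R_B}{R_0}\ .$$
The probability densities $B^{-1}\sum_0^{B-1}\lambda_b$ and $B^{-1}\sum_1^B\lambda_b$ are at
most $\rho/(B\alpha)$, and $B\alpha\to1$. Both therefore converge to $\rho$ in $L^1$, with
uniform bounds and supports, and their entropies converge to $h(\rho)$. Thus
$\liminf h(\rho^\#)\ge h(\rho)$ as $B\to\infty$.

\emph{Polynomials.} For $1\le b\le B$ let $Q_b$ have $N$ zeros in $\supp\lambda_b$, chosen as
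in \eqref{approx}. Let $w$ be uniform on the circle $|w|=s$, where $0<s\le R_b$. By Jensen's
formula, the law of a random root of $Q_b(z)=w^N$ has the potential
$\max\{N^{-1}\log|Q_b|,\log s\}$. As $N\to\infty$ this converges in $L^1_{\rm loc}$ to
$\max\{U^{\lambda_b},\log s\}$, which equals $U^{\lambda_b}$ since $s\le r(\lambda_b)$. All the
roots lie within distance $R_B$ of $\supp\rho$. Taking Laplacians and averaging over $s$ and
$b$, we see that the boundary law converges weakly to $B^{-1}\sum_1^B\lambda_b$. It remains to
take $N$ large enough for each $B$.
\end{proof}

A model carries a random motion from its center to its boundary law. Run a planar Brownian
motion from $t=0$ until it first meets the unit circle, at the point $e^{i\theta}$. For
$w\in\Omega_b$ and $Q_b=\prod(z-\zeta_k)$, consider the equation
\begin{equation}\label{curve}
\prod_{k=1}^N(z-t\zeta_k)=w^N\ .
\end{equation}
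Its roots are simple at $t=0$, so they are simple for all but finitely many $t$. Almost surely
the path avoids the exceptional values, and the root $z=w$ continues uniquely along it. Call
its final value $Tw$; this is a measurable function of $w$ and the path. \emph{The same path is
used for all points and all models.}

\begin{Lem}[Motion]
{\rm(a)} For almost every path, the map $w\mapsto e^{-i\theta}Tw$ carries $\rho^\#$ to
$\tilde\rho$.

{\rm(b)} Let $T_1,\dots,T_m$ be the motions of $m$ models, let $w_j$ lie in an annulus of the
$j$-th model, and let $q_1,\dots,q_l$ be holomorphic polynomials on $\CC^m$. Then
\begin{equation}\label{subh}
\EE\log\sum_k|q_k(T_1w_1,\dots,T_mw_m)|^2\ge\log\sum_k|q_k(w_1,\dots,w_m)|^2\ .
\end{equation}
\end{Lem}

\begin{proof}
By Fubini's theorem, for almost every path $Tw$ is defined for almost every $w$. Fix such a
path. Given $b$ and $w^N$, the point $w$ is uniform among the roots of \eqref{curve} at $t=0$,
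and continuation is a bijection from these to the roots at $t=e^{i\theta}$. Hence
$e^{-i\theta}Tw$ is a uniformly chosen root of $Q_b(z)=(e^{-i\theta}w)^N$. The law of $w$ on
$\Omega_b$ is rotation invariant, so (a) follows.

The roots $z_j(t)$ are bounded for $|t|\le1$ and locally holomorphic off a finite set. For
$\varepsilon>0$ the function $\log(\varepsilon+\sum|q_k(z_1(t),\dots,z_m(t))|^2)$ is therefore
bounded, and each of its local branches is smooth and subharmonic. By It\^o's formula its
continuation along the path is a bounded local submartingale, hence a submartingale. Optional
stopping and $\varepsilon\to0$ give (b).
\end{proof}

\section{Symmetrization for repulsive interactions}

Write $\sigma$ for the normalized measure on $S^n$, and
$$H(\xi_1,\dots,\xi_m)=\sum_{i<j}\beta_{ij}\log|\xi_i-\xi_j|\ .$$
For a probability measure $\nu=\rho\,\sigma$ let $D(\nu)=\int\rho\log\rho\,d\sigma\ge0$, and
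let $D(\nu)=\infty$ if $\nu$ has no density. This functional is weakly lower semicontinuous.

Fix $A\ge1$. For probability measures $\mu=(\mu_1,\dots,\mu_m)$ with product $\pi_\mu$, let
$\mathcal C(\mu)$ be the set of probability measures $P$ on $(S^n)^m$ that have marginals
$\mu_i$ and satisfy $P\le A\pi_\mu$. It contains $\pi_\mu$. Define
$$J(\mu)=\sup_{P\in\mathcal C(\mu)}\int H\,dP\ ,\qquad
G(\mu)=J(\mu)+\sum_ia_iD(\mu_i)\ ,$$
the latter when all the entropies are finite.

\begin{Lem}[Continuity]
If $\mu^k\to\mu$ weakly, then $\limsup J(\mu^k)\le J(\mu)$. If moreover the entropies
$D(\mu_i^k)$ are bounded, then $J(\mu^k)\to J(\mu)$ and $J(\mu)$ is finite.
\end{Lem}

\begin{proof}
Weak limit points of measures $P^k\in\mathcal C(\mu^k)$ belong to $\mathcal C(\mu)$, and $H$ is
upper semicontinuous. This proves the first assertion.

For the second, let $\psi_M=(-H-M)^+$ for $M\ge0$, and choose $s>0$ so small that $e^{-sH}$ is
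integrable. By rotation invariance, the integral of $e^{s\psi_0}$ over all variables except
$\xi_j$ does not depend on $\xi_j$. Apply the inequality
$\int\psi\,d\nu\le D(\nu)+\log\int e^\psi$ on $(S^n)^{m-1}$ to $\psi=s\psi_0$. It gives
$\int\psi_0\prod_{i\ne j}d\mu_i^k\le C$, uniformly in $\xi_j$ and $k$. Also, for $L>1$ the set
where the density of $\mu_j^k$ exceeds $L$ has $\mu_j^k$-measure at most $C/\log L$. Thus
$$\int\psi_M\,d\pi_{\mu^k}\le L^m\int\psi_M\,d\xi+\frac{C'}{\log L}\ ,$$
and the left side tends to $0$ as $M\to\infty$, uniformly in $k$. The same bound holds for
$\mu$, so $J(\mu)$ is finite.

Choose couplings of $\mu_i$ with $\mu_i^k$ whose mean displacement tends to $0$, and regard
them as Markov kernels. Applied independently to the coordinates, they carry $\pi_\mu$ to
$\pi_{\mu^k}$. So they carry any $P\in\mathcal C(\mu)$ to some $P^k\in\mathcal C(\mu^k)$, and
$P^k\to P$ weakly. Since $H+\psi_M$ is continuous,
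$$\liminf_k\int H\,dP^k\ge\int H\,dP-A\sup_k\int\psi_M\,d\pi_{\mu^k}\ .$$
Let $M\to\infty$.
\end{proof}

Let $W$ be the quadratic Wasserstein distance for the chordal metric $|\xi-\xi'|$.

\begin{thm}[Symmetrization]\label{thm:sym}
Let $n\ge2$ and let $\mathcal R$ be the group of rotations of a two-dimensional subspace of
$\real^{n+1}$. If $\mu_1,\dots,\mu_m$ have finite entropy, there are $\mathcal R$-invariant
probability measures $\mu_1^\#,\dots,\mu_m^\#$ such that
\begin{equation}\label{sym}
G(\mu^\#)\le G(\mu)\ ,\qquad
D(\mu_i^\#)+\frac n4\,W(\mu_i^\#,\mu_i)^2\le D(\mu_i)\ .
\end{equation}
\end{thm}

\begin{proof}
Project stereographically from a point fixed by $\mathcal R$, so that $\xi=\xi(x)$ with
$x=(z,y)\in\CC\times\real^{n-2}$, and $\mathcal R$ acts by $e^{i\theta}x=(e^{i\theta}z,y)$.
Measures on the sphere and on $\real^n$ are identified by this map. Put
$\Theta(x)=\log(1+|x|^2)$ and $H_0=\sum_{i<j}\beta_{ij}\log|x_i-x_j|$. Then
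$d\sigma=c\,e^{-n\Theta}dx$, and
\begin{equation}\label{flat}
H=H_0-n\sum_ia_i\Theta(x_i)+{\rm const}\ ,\qquad
D(\nu)=n\int\Theta\,d\nu-h(\nu)-\log c
\end{equation}
for bounded, compactly supported densities $\nu$ on $\real^n$.

\emph{Approximation.} By truncating and then averaging over small dyadic cubes, $\mu_i$ can be
approximated, both weakly and in the value of $D$, by compactly supported step densities on
$\real^n$. A step density is a finite mixture of products of a bounded planar density in $z$
with the uniform density of a cube in $y$, the cubes being disjoint. Its entropy $h$ is the
entropy of its $y$-marginal plus the mean entropy of the planar densities. Apply
Theorem~\ref{thm:plane} over each cube. Replacing each planar density by the center of its
model gives an $\mathcal R$-invariant density $\nu_i$, and replacing it by the boundary law
gives a compactly supported measure $\tilde\nu_i$. Put
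$$e_i=n\int\Theta\,d\tilde\nu_i-h(\nu_i)-\log c\ .$$
By Theorem~\ref{thm:plane}, \eqref{flat} and a diagonal argument, there is a sequence of such
constructions along which
\begin{equation}\label{diag}
\tilde\nu_i\to\mu_i\ \text{ weakly}\ ,\qquad\limsup e_i\le D(\mu_i)\ .
\end{equation}

\emph{The energy.} Fix one construction. Let $T_i$ act on $x=(z,y)$ by moving $z$ with the
model that lies over $y$, and leaving $y$ fixed. For almost every path, $e^{-i\theta}T_i$
carries $\nu_i$ to $\tilde\nu_i$. So the product of these maps carries any
$P\in\mathcal C(\nu)$ to some $P'\in\mathcal C(\tilde\nu)$. The function $H_0$ is unchanged
when all points are rotated together. Since $|x_i-x_j|^2=|z_i-z_j|^2+|y_i-y_j|^2$, inequality
\eqref{subh} gives $\EE\int H_0\,dP'\ge\int H_0\,dP$. Taking the supremum over $P$ and using
\eqref{flat},
$$J(\nu)+n\sum a_i\int\Theta\,d\nu_i\le J(\tilde\nu)+n\sum a_i\int\Theta\,d\tilde\nu_i\ .$$
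After subtracting $\sum a_i(h(\nu_i)+\log c)$ this reads
\begin{equation}\label{energy}
G(\nu)\le J(\tilde\nu)+\sum a_ie_i\ .
\end{equation}

\emph{The entropy.} For $x\ne0$ a direct calculation shows that
$$(1+|x'|^2)\Big(1-\frac14|\xi(x')-\xi(x)|^2\Big)
=\frac{|x|^2}{1+|x|^2}\,\Big|x'+\frac x{|x|^2}\Big|^2\ .$$
Keep $x$ fixed and apply \eqref{subh} to the right side with $x'=T_ix$. Since
$\log(1-u)\le-u$,
\begin{equation}\label{gain}
\EE\,\Theta(T_ix)-\frac14\,\EE\,|\xi(T_ix)-\xi(x)|^2\ge\Theta(x)\ .
\end{equation}
If $x$ has law $\nu_i$, then for almost every path the pair
$(e^{-i\theta}x,e^{-i\theta}T_ix)$ couples $\nu_i$ with $\tilde\nu_i$. Integrating \eqref{gain}
therefore gives
\begin{equation}\label{entropy}
D(\nu_i)+\frac n4\,W(\nu_i,\tilde\nu_i)^2\le e_i\ .
\end{equation}

\emph{The limit.} By \eqref{diag} and \eqref{entropy} the entropies $D(\nu_i)$ are bounded.
Pass to a subsequence along which each $\nu_i$ converges weakly on the sphere, to an
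$\mathcal R$-invariant measure $\mu_i^\#$. The continuity lemma gives $J(\nu)\to J(\mu^\#)$ and
$\limsup J(\tilde\nu)\le J(\mu)$. Now \eqref{sym} follows from \eqref{diag}, \eqref{energy},
\eqref{entropy} and the lower semicontinuity of $D$.
\end{proof}

For probability densities $\rho_1,\dots,\rho_m$ on $S^n$ define
$$H_\rho=H+\sum_ia_i\log\rho_i(\xi_i)
=\sum_{i<j}\beta_{ij}\log\Big(|\xi_i-\xi_j|\,[\rho_i(\xi_i)\rho_j(\xi_j)]^{1/2n}\Big)\ .$$
If every $\rho_i$ is the Jacobian of the same conformal map $\phi$, then
$H_\rho=H(\phi\xi_1,\dots,\phi\xi_m)$. In general $H_\rho$ is the energy as measured in the
conformal metrics with volume elements $\rho_i\,d\sigma$.

\begin{thm}[Comparison of Energy Distributions]\label{thm:major}
Let $n\ge2$, and let $\mu_i=\rho_i\sigma$ be probability measures of finite entropy. For every
convex nondecreasing function $\Phi:\real\to[0,\infty)$
\begin{equation}\label{major}
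\int_{(S^n)^m}\Phi(H_\rho)\,d\pi_\mu\ge\int_{(S^n)^m}\Phi(H)\,d\xi\ .
\end{equation}
If equality holds for one strictly convex $\Phi$, then $\int H_\rho\,d\pi_\mu=\int H\,d\xi$.
\end{thm}

\begin{proof}
Fix $A$ and consider all $m$-tuples $\mu'$ with $\sum D(\mu_i')\le\sum D(\mu_i)$ and
$G(\mu')\le G(\mu)$. By the continuity lemma they form a weakly compact set, so one of them,
say $\mu^*$, has the least total entropy. Any symmetrization of $\mu^*$ from
Theorem~\ref{thm:sym} lies in the same set. By the second inequality in \eqref{sym} it must
equal $\mu^*$. Thus each $\mu_i^*$ is invariant under the rotations of every plane, and so
$\mu_i^*=\sigma$. It follows that $G(\mu)\ge J(\sigma,\dots,\sigma)$. A rotation-invariant
probability measure on $(S^n)^m$ has uniform marginals, so
\begin{equation}\label{key}
G(\mu)\ge\int H\,dP_0\qquad\text{for every rotation-invariant probability measure }
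P_0\le A\,d\xi\ .
\end{equation}

Suppose that the set $\{H>u\}$ has positive measure. Call this measure $1/A$, and let $P_0$ be
the normalized restriction of $d\xi$ to the set. For every $P\in\mathcal C(\mu)$
$$A\int(H_\rho-u)^+\,d\pi_\mu\ge\int(H_\rho-u)\,dP=\int H\,dP+\sum a_iD(\mu_i)-u\ .$$
Take the supremum over $P$ and use \eqref{key}. The result is
\begin{equation}\label{stop}
\int(H_\rho-u)^+\,d\pi_\mu\ge\int(H-u)^+\,d\xi\ ,
\end{equation}
which is trivial for the remaining values of $u$. Since
$\Phi(t)=\Phi(-\infty)+\int(t-u)^+\,d\Phi'(u)$, inequality \eqref{major} follows.

If $\Phi$ is strictly convex, the measure $d\Phi'$ has full support. Both sides of \eqref{stop}
are finite and continuous in $u$, because $H_\rho\in L^1(\pi_\mu)$. So equality in
\eqref{major} forces equality in \eqref{stop} for all $u$. Add $u$ to both sides and let
$u\to-\infty$.
\end{proof}

\section{The reversed inequality and its extremals}

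Letting $u\to-\infty$ in \eqref{stop} with $m=2$ gives a new proof of the logarithmic
Hardy-Littlewood-Sobolev inequality of Beckner \cite{B93} and Carlen and Loss \cite{CL}. Their
theorem states that for $n\ge1$ and every probability density $\rho$ of finite entropy on $S^n$
\begin{equation}\label{logHLS}
\delta(\rho)=\frac1n\int\rho\log\rho\,d\sigma
+\iint\log|\xi-\xi'|\,\big(\rho(\xi)\rho(\xi')-1\big)\,d\xi\,d\xi'\ge0\ ,
\end{equation}
with equality if and only if $\rho$ is the Jacobian of a conformal map, that is, a multiple of
$(1-v\cdot\xi)^{-n}$ with $|v|<1$. This description of equality is used below.

The integral in \eqref{main} factors over the connected components of the graph whose edges are
the pairs with $\beta_{ij}>0$. So there is no loss in assuming that this graph is connected.

\begin{thm}[Reversed Multilinear Hardy-Littlewood-Sobolev Inequality]\label{thm:HLS}
Let $n\ge2$ and $m\ge2$. Let the exponents $\beta_{ij}\ge0$ define a connected graph, and let
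$p_i$ be given by \eqref{exponents}. Then \eqref{main} holds for all nonnegative
$F_i\in L^{p_i}(S^n)$. If no $F_i$ is zero, equality holds if and only if
$$F_i(\xi)=c_i\,(1-v\cdot\xi)^{-n/p_i}\qquad\text{almost everywhere}$$
with constants $c_i>0$ and a common vector $v\in\real^{n+1}$, $|v|<1$.
\end{thm}

\begin{proof}
Normalize so that $\rho_i=F_i^{p_i}$ are probability densities, and assume that the left side
of \eqref{main} is finite. The integral of $e^H\prod_{j\ne i}F_j$ over the variables other than
$\xi_i$ is a strictly positive, lower semicontinuous function of $\xi_i$. It therefore has a
positive lower bound, and so $F_i\in L^1$. Thus $\rho_i\in L^{1+a_i}$ with $a_i>0$, and
$\rho_i$ has finite entropy. The left side of \eqref{main} is $\int e^{H_\rho}\,d\pi_\mu$, so
the inequality is the case $\Phi(t)=e^t$ of Theorem~\ref{thm:major}.

If equality holds, the same theorem gives
\begin{align*}
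0&=\int H_\rho\,d\pi_\mu-\int H\,d\xi\\
&=\frac12\sum_{i<j}\beta_{ij}\Big[\delta(\rho_i)+\delta(\rho_j)
-\iint\log|\xi-\xi'|\,(\rho_i-\rho_j)(\xi)\,(\rho_i-\rho_j)(\xi')\,d\xi\,d\xi'\Big]\ .
\end{align*}
The kernel $-\log|\xi-\xi'|$ is strictly positive definite on functions of mean zero. Hence
$\rho_i=\rho_j$ and $\delta(\rho_i)=0$ on every edge. By connectedness and the equality case of
\eqref{logHLS}, all the $\rho_i$ equal the Jacobian of one conformal map $\phi$. Conversely, for
such densities the change of variables $\xi_i\mapsto\phi\xi_i$ gives equality.
\end{proof}

With a common density $\rho$ and a common exponent $\beta$, the left side of \eqref{main} is the
partition function of $m$ charges at inverse temperature $\beta$ in the conformal metric with
volume element $\rho\,d\sigma$. The theorem says that among metrics of unit volume the round
ones are its only minimizers. Stereographic projection gives the Euclidean form.

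\begin{Cor}
Under the hypotheses of Theorem~\ref{thm:HLS}, for nonnegative $f_i\in L^{p_i}(\real^n)$
\begin{gather*}
\int_{\real^{mn}}\prod_if_i(x_i)\prod_{i<j}|x_i-x_j|^{\beta_{ij}}\,dx
\ge C\prod_i\|f_i\|_{L^{p_i}(\real^n)}\ ,\\
C=\Big[\frac{\Gamma(n)}{(4\pi)^{n/2}\,\Gamma(n/2)}\Big]^{\sum a_i}
\int_{(S^n)^m}\prod_{i<j}|\xi_i-\xi_j|^{\beta_{ij}}\,d\xi\ .
\end{gather*}
The nonzero extremals are exactly $f_i=c_i(s^2+|x-x_0|^2)^{-n/p_i}$, with common $s>0$ and
$x_0\in\real^n$.
\end{Cor}

\begin{proof}
Put $f_i(x)=(2/(1+|x|^2))^{n/p_i}F_i(\xi(x))$. The area of $S^n$ is
$(4\pi)^{n/2}\Gamma(n/2)/\Gamma(n)$.
\end{proof}

The limit of zero temperature compares weighted Fekete points with those of the round sphere.
The case $m=2$ is an inequality of Chen \cite{Chen}.

\begin{Cor}
For $n\ge2$ and any probability densities $\rho_i$ on $S^n$
$$\esssup\ \prod_i\rho_i(\xi_i)^{a_i}\prod_{i<j}|\xi_i-\xi_j|^{\beta_{ij}}
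\ \ge\ \max\ \prod_{i<j}|\xi_i-\xi_j|^{\beta_{ij}}\ .$$
\end{Cor}

\begin{proof}
Apply \eqref{main} with exponents $s\beta_{ij}$ and $F_i=\rho_i^{1+sa_i}$. Take $s$-th roots and
let $s\to\infty$.
\end{proof}

\section{The circle and complex projective space}

On the circle there is no room for a holomorphic motion. For a single density the monotone
transport map serves instead, as it does in the proof of the one-dimensional logarithmic
inequality in \cite{BCC}.

\begin{thm}\label{thm:circle}
Theorems~\ref{thm:major} and \ref{thm:HLS} hold for $n=1$ when $\rho_1=\dots=\rho_m$, where
$\rho_i=F_i^{p_i}$ in the second case. In particular, for $\beta>0$ and $1/p=1+(m-1)\beta/2$
$$\int_{(S^1)^m}\prod_iF(\xi_i)\prod_{i<j}|\xi_i-\xi_j|^\beta\,d\xi
\ge\frac{\Gamma(1+m\beta/2)}{\Gamma(1+\beta/2)^m}\ \|F\|_{L^p(S^1)}^m\ .$$
\end{thm}

\begin{proof}
The hypothesis $n\ge2$ was used only to obtain \eqref{key}, so it suffices to prove that
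inequality. Mollification does not increase the entropy and $J$ is upper semicontinuous, so the
common density $\rho$ may be assumed smooth and positive. Let $T$ be an increasing
diffeomorphism of $\real$ that commutes with translation by $2\pi$ and carries $\sigma$ to
$\rho\sigma$. Then $T'=1/\rho\circ T$. For $0<y-x<2\pi$ put
$$u(x,y)=\log\Big(2\sin\frac{Ty-Tx}2\Big)-\frac12\log\big(T'(x)T'(y)\big)\ .$$
This function solves Liouville's equation $u_{xy}=e^{-2u}$. Let $U(s)$ be the mean of
$u(x,x+s)$ over a period. The mean of $u_{xy}+u_{yy}$ along the same line is zero, so Jensen's
inequality gives $U''\le-e^{-2U}$. The function $U_0(s)=\log(2\sin(s/2))$ satisfies
$U_0''=-e^{-2U_0}$, and $U-U_0\to0$ at both ends of $(0,2\pi)$. At a negative minimum of
$U-U_0$ we would have $(U-U_0)''\le e^{-2U_0}-e^{-2U}<0$, which is impossible. Hence
$U\ge U_0$.

Given $P_0$ as in \eqref{key}, apply $T$ to each coordinate to obtain $P\in\mathcal C(\mu)$.
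Because $P_0$ is rotation invariant and the mean of $-\log T'$ is $D(\rho\sigma)$, the
inequality $U\ge U_0$ gives
$$\int\log|\xi_i-\xi_j|\,dP+D(\rho\sigma)\ge\int\log|\xi_i-\xi_j|\,dP_0\ .$$
Multiply by $\beta_{ij}$ and sum, noting that $\sum a_i=\sum_{i<j}\beta_{ij}$. This is
\eqref{key}. The explicit constant is Dyson's integral \cite{For}.
\end{proof}

The inequality $U\ge U_0$ is a logarithmic strengthening of the centro-affine chord inequality
conjectured by Tabachnikov \cite{Tab}.

\begin{Rem}
For $n=1$ and unrelated functions $F_i$, inequality \eqref{main} can fail. Take $m=5$ with
indices modulo $5$. Let $\beta_{ij}=s$ for $i-j=\pm1$ and $\beta_{ij}=(1+\varepsilon)s$ for
$i-j=\pm2$, so that all $p_i$ have a common value $p$. Write $\xi_j=e^{i\theta_j}$,
$\omega=e^{2\pi i/5}$, and $\langle\cdot\rangle$ for the mean with weight $e^H$. Expanding
\eqref{main} to second order in $t$ at $F_j=1+t\operatorname{Re}(\omega^{2j}\xi)$ would give
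\begin{equation}\label{second}
\Big\langle\Big|\sum_j\omega^{2j}\xi_j\Big|^2\Big\rangle\ge5p\ .
\end{equation}
In each cyclic ordering $H$ is a strictly concave function of the angles modulo rotation. For
$\varepsilon=0$ its maxima are the regular pentagons with arbitrary labels. For small
$\varepsilon>0$ only the two natural orderings compete, and by symmetry the maxima are
$\xi_j=\omega^{\pm j}$ up to rotation. There the Hessian of $-H$ is a circulant matrix with
eigenvalues
$$L_k=\frac12\sum_{j=1}^4\beta_{0j}\,\frac{\sin^2(\pi jk/5)}{\sin^2(\pi j/5)}\ .$$
As $s\to\infty$, Laplace's method shows that the left side of \eqref{second} is asymptotic to
$\frac52(1/L_1+1/L_3)$, while $5p=5/(1+L_1)\sim5/L_1$. For $\varepsilon=0$ one has $L_1=2s$ and
$L_3=3s$. So \eqref{second} fails for small $\varepsilon>0$ and large $s$.
\end{Rem}

Inequality \eqref{subh} applies to any polynomial, so the method is not confined to pair
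interactions. Let $\sigma$ now be the Fubini-Study probability measure on $\CC P^k$, with affine
coordinates $x\in\CC^k$. Fix a degree $\ell\ge1$ and let $m=\binom{k+\ell}k$. Let
$V(x_1,\dots,x_m)=\det(x_j^\alpha)_{|\alpha|\le\ell,\ j\le m}$ be the Vandermonde determinant,
and put
$$H=\log|V|-\frac\ell2\sum_j\log(1+|x_j|^2)\ ,\qquad a_i=\frac\ell{2(k+1)}\ ,\qquad
H_\rho=H+\sum_ia_i\log\rho_i\ .$$

\begin{thm}\label{thm:proj}
With these definitions, inequality \eqref{major} holds on $(\CC P^k)^m$.
\end{thm}

\begin{proof}
The function $e^H$ is the pointwise norm of a holomorphic section that is not identically zero.
It is continuous on $(\CC P^k)^m$ and invariant under $U(k+1)$, and $e^{-sH}$ is integrable for
small $s>0$. These are the only properties of $H$ used in the continuity lemma.

In the proof of Theorem~\ref{thm:sym} take $x=(z,y)\in\CC\times\CC^{k-1}$ and $H_0=\log|V|$.
Then \eqref{flat} holds with $k+1$ in place of $n$. The modulus $|V|$ is unchanged when all the
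$z_j$ are rotated together, and $V$ is a polynomial in $z_1,\dots,z_m$ when the $y_j$ are fixed.
So \eqref{energy} follows as before. Use the invariant metric $\Delta$ defined by
$$(1+|x'|^2)\big(1-\Delta(x,x')^2\big)=\frac{|1+x'\cdot\bar x|^2}{1+|x|^2}\ .$$
Applying \eqref{subh} to the right side gives \eqref{gain} with $\Delta^2$ in place of
$\frac14|\xi-\xi'|^2$. Thus \eqref{sym} holds with $k+1$ in place of $n/4$, for the circle group
$z\mapsto e^{i\theta}z$ and each of its unitary conjugates. These groups generate $PU(k+1)$,
which acts transitively. The proof of Theorem~\ref{thm:major} now applies without change.
\end{proof}

\begin{Cor}
Let $w\ge0$ be a weight on $\CC^k$ with $\int(1+|x|^2)^\ell w\,dx<\infty$, and let
$p=(k+1)/(k+\ell+1)$. Then
$$\det\Big[\int_{\CC^k}x^\alpha\,\bar x^{\alpha'}w\,dx\Big]_{|\alpha|,|\alpha'|\le\ell}
\ \ge\ \Big(\frac{k!}{\pi^k}\int_{\CC^k}w^p\,dx\Big)^{m/p}
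\prod_{|\alpha|\le\ell}\frac{\pi^k\,\alpha!\,(\ell-|\alpha|)!}{(k+\ell)!}\ ,$$
with equality for $w_0=(1+|x|^2)^{-(k+\ell+1)}$.
\end{Cor}

\begin{proof}
The determinant equals $\frac1{m!}\int|V|^2\prod w(x_j)\,dx$. Scale $w$ so that
$\rho=(w/w_0)^p$ is a probability density for $\sigma$. The moment condition says that
$\rho\in L^{1/p}(\sigma)$, so $\rho$ has finite entropy. Theorem~\ref{thm:proj} with
$\Phi(t)=e^{2t}$ shows that the determinant is at least its value for $w_0$. For $w_0$ the
matrix is diagonal, with the entries displayed in the product, and $\int w_0^p\,dx=\pi^k/k!$.
\end{proof}

For $k=1$ the extremals of this corollary are described by Theorem~\ref{thm:HLS}. For $k\ge2$
the cases of equality are not determined here.

\end{document}
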